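\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}

\title{Large equilateral sets in subspaces of $\ell_\infty^n$ of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a subspace of $\ell_\infty^n$ of dimension $d$ and codimension $k$ contains at least $2^n(k/47n)^{k/2}$ equidistant points, which is optimal up to the constant $47$, and also at least $\exp(cd/\log^2(2n/d))$ such points. Hence Petty's conjecture holds whenever the unit ball is a polytope with at most $\exp(c\sqrt{d/\log d})$ pairs of facets. We also prove a bound that does not depend on $n$: every $d$-dimensional normed space contains an equilateral set of cardinality $d^{1/7-o(1)}$. The previous general bound was $\exp(\Omega(\sqrt{\log d}))$.
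\end{abstract}

\section{Introduction}

A subset of a normed space $X$ is \emph{$\lambda$-equilateral} if any two of its points are at distance $\lambda>0$, and \emph{equilateral} if this holds for some $\lambda$. We write $e(X)$ for the largest size of an equilateral subset of $X$. By results of Petty \cite{Petty} and Soltan \cite{Soltan}, $e(X)\le 2^{\dim X}$. In the other direction the central problem is the following.

\begin{conjecture}[Petty \cite{Petty}]\label{petty}
Every $d$-dimensional normed space $X$ satisfies $e(X)\ge d+1$.
\end{conjecture}

This is known for $d\le3$ \cite{Petty}, for $d=4$ \cite{Makeev}, and, by recent independent work of Chalmers and of Yang, for $d=5$ (see \cite{Yang}). To our knowledge, the best lower bound valid in all spaces has been the bound $e(X)\ge\exp(c\sqrt{\log d})$ of Swanepoel and Villa \cite{SV}. Throughout, $c$ and $C$ denote positive absolute constants whose values may change from line to line.

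Every finite-dimensional norm can be approximated by subspaces of $\ell_\infty^n=(\R^n,\|\cdot\|_\infty)$, so these form a natural class to study. Kobos \cite{Kobos} obtained an exponential lower bound for hyperplanes of $\ell_\infty^n$. For codimension $k$, Frankl \cite{Frankl} proved $e(X)\ge 2^{n-k}/(n-k)^k$, together with two further bounds which are better for small $n$ or large $k$. When $k$ is proportional to $n$, all three are at most polynomial in $n$. We prove the following.

\begin{theorem}\label{main}
Let $X$ be a subspace of $\ell_\infty^n$ of dimension $d\ge1$ and codimension $k=n-d\ge1$. Then
\begin{align}
e(X)&\ge 2^n\left(\frac{k}{47n}\right)^{k/2},\quad\text{and}\label{first}\\
e(X)&\ge \exp\left(\frac{c\,d}{\log^2(2n/d)}\right).\label{second}
\end{align}
Moreover, for all $1\le k<n$ there is a subspace $X\subseteq \ell_\infty^n$ of codimension $k$ with
\begin{equation}\label{upper}
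e(X)\le 2^n\left(\frac{2k}{n}\right)^{k/2}.
\end{equation}
\end{theorem}

Thus \eqref{first} is sharp up to a factor $C^k$. In particular, for fixed $k$ the smallest possible value of $e(X)$ has order $2^n/n^{k/2}$. Inequality \eqref{second} takes over for large $k$, and it is exponential in $d$ whenever $n=O(d)$. We have not optimised constants, and for small $n$ the bounds of \cite{Frankl} can be better.

Frankl deduced Conjecture~\ref{petty} for unit balls with at most $\frac43d-o(d)$ pairs of facets. From \eqref{second} we obtain a superpolynomial range.

\begin{corollary}\label{poly}
Let $d\ge2$. If the unit ball of a $d$-dimensional normed space $X$ is a polytope with at most $\exp(c\sqrt{d/\log d})$ pairs of opposite facets, then $e(X)\ge d+1$.
\end{corollary}

The proof of \eqref{second} builds on the topological Figiel--Lindenstrauss--Milman theorem of Frick, Hosseini, Myzelev, Narnapatti and Vasileuski \cite{FHMNV}. Their bound on the index of a partial sign matrix in terms of its VC dimension can already be used to derive $e(X)\ge\exp(cd/\log^3n)$. We remove one logarithm, and replace $n$ by $2n/d$ in the other two.

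Theorem~\ref{main} gives nothing once $n$ exceeds $\exp(\sqrt d)$. Our last result covers every codimension, and in fact every norm.

\begin{theorem}\label{general}
Every normed space $X$ of dimension $d\ge2$ satisfies
\[
e(X)\ge c\left(\frac{d}{\log^3d}\right)^{1/7}.
\]
\end{theorem}

Like the arguments of Brass \cite{Brass}, Dekster \cite{Dekster} and Swanepoel and Villa \cite{SV}, the proof ends with Brouwer's fixed point theorem. Unlike them, it does not need a subspace close to $\ell_2^m$ or $\ell_\infty^m$. Theorem~\ref{general} falls short of Conjecture~\ref{petty}, which remains open. We also do not know the right power of the logarithm in \eqref{second}.

\section{Norms with polytopal unit ball}

\begin{proof}[Proof of Corollary~\ref{poly}]
Write the unit ball as $\{x:|f_j(x)|\le1,\ 1\le j\le n\}$, with one linear functional for each pair of facets. Then $x\mapsto(f_1(x),\dots,f_n(x))$ embeds $X$ isometrically in $\ell_\infty^n$. If $n=d$, then $e(X)=2^d$. Otherwise \eqref{second} and $\log(2n/d)\le\log n$ give $e(X)\ge\exp(c\,d/\log^2n)$. This is at least $d^2\ge d+1$ as soon as $\log^2n\le cd/(2\log d)$.
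\end{proof}

\section{Large equilateral sets in subspaces of $\ell_\infty^n$}

\subsection*{Notation}

The $j$-th coordinate of $x$ is $x^j$, the scalar product is $x\cdot y$, and $|x|$ is the Euclidean norm. We write $[n]=\{1,\dots,n\}$. For symmetric matrices, $A\preceq B$ means that $B-A$ is positive semidefinite. Logarithms are natural unless a base is shown.

\subsection*{Idea of the constructions}

Two points in a cube of side length $2$ are at distance $2$ in $\ell_\infty^n$ exactly when they lie on opposite facets. For \eqref{first} we choose $k$ coordinates by maximising a determinant, as in \cite{Frankl}, and put signs in the other coordinates. An entropy estimate then places many of the resulting points in one cube.

For \eqref{second} we use the vertices of the unit ball of $X$. If they contain no large equilateral set, then a short list of sign vectors describes the facets on which they lie. A topological argument shows that this forces $d$ to be small.

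\subsection*{Proof of Theorem~\ref{main}}

\begin{proof}[Proof of \eqref{first}]
Let $X$ be the kernel of a $k\times n$ matrix, and choose a $k\times k$ submatrix whose determinant has the largest absolute value. Multiplying by its inverse and permuting coordinates, we may assume that the matrix is $(-M\mid I)$ and that all its $k\times k$ minors lie in $[-1,1]$. Then $X=\{(x,Mx):x\in\R^d\}$, and the Cauchy--Binet formula gives $\det(I+MM^T)\le\binom nk$.

Let $\varepsilon$ and $U$ be independent and uniform in $\{\pm1\}^d$ and $[-1,1]^k$ respectively. The density of $Y=M\varepsilon+U$ at $y$ is $2^{-n}$ times the number of sign vectors $\varepsilon$ with $\|M\varepsilon-y\|_\infty\le1$. The corresponding points $(\varepsilon,M\varepsilon)$ form a $2$-equilateral subset of $X$. So the density is at most $2^{-n}e(X)$, and the differential entropy of $Y$ is at least $\log(2^n/e(X))$.

The covariance matrix of $Y$ is $MM^T+I/3$, and the Gaussian law maximises entropy for a given covariance. Therefore
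\[
\frac{2^n}{e(X)}\le(2\pi\ee)^{k/2}\binom nk^{1/2}\le\left(\frac{2\pi\ee^2n}{k}\right)^{k/2}\le\left(\frac{47n}k\right)^{k/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{upper}]
Split $[n]$ into $k$ blocks of sizes $n_i\ge n/(2k)$. Let $X$ consist of the vectors whose coordinates sum to zero on each block. A $1$-equilateral subset of $X$ can be translated into $[0,1]^n$, after which all its points have the same block sums $s_1,\dots,s_k$.

Round each point to a vector in $\{0,1\}^n$ with block sums $\lfloor s_i\rfloor$, leaving its integer coordinates unchanged. This is possible because $s_i$ lies between the number of ones and the number of non-zero coordinates in block $i$. Two distinct points take the values $0$ and $1$ in some coordinate, so their roundings differ. Hence
\[
e(X)\le\prod_i\binom{n_i}{\lfloor n_i/2\rfloor}\le\prod_i \frac{2^{n_i}}{\sqrt{n_i}}\le 2^n\left(\frac{2k}n\right)^{k/2}.\qedhere
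\]
\end{proof}

For \eqref{second} we need two lemmas. The first adapts the halving argument that Alon, Hanneke, Holzman and Moran \cite{AHHM} used for partial concept classes.

\begin{lemma}\label{halving}
Let $V\subseteq[-1,1]^n$ be a finite set whose $2$-equilateral subsets have fewer than $2^{L+1}$ points, where $1\le L\le n$ is an integer. Then there is a set $H\subseteq\{\pm1\}^n$ with $|H|\le(\ee n/L)^L$ such that for each $v\in V$, some $h\in H$ satisfies $h^j=v^j$ whenever $|v^j|=1$.
\end{lemma}

\begin{proof}
For $W\subseteq V$ let $\omega(W)$ be the largest size of a $2$-equilateral subset of $W$, and let $W_{j,s}=\{w\in W:w^j=s\}$. Every point of $W_{j,1}$ is at distance $2$ from every point of $W_{j,-1}$, so $\omega(W)\ge\omega(W_{j,1})+\omega(W_{j,-1})$.

Given $v\in V$, start with $W=V$ and go through $j=1,\dots,n$. At step $j$ let $s\in\{\pm1\}$ maximise $\omega(W_{j,s})$, taking $s=1$ in case of a tie. If $v^j\ne-s$, put $h^j=s$. If $v^j=-s$, put $h^j=-s$, replace $W$ by $W_{j,-s}$, and mark $j$.

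The point $v$ stays in $W$, and each marked step at least halves $\omega(W)$. So at most $L$ indices are marked. The set of marked indices determines $h$, so at most $\sum_{i\le L}\binom ni\le(\ee n/L)^L$ vectors $h$ arise.
\end{proof}

The second lemma is a version of the theorem of \cite{FHMNV} for well-spread vectors. The method, which bounds the dimensions of Morse cells by a trace estimate, is theirs.

\begin{lemma}\label{morse}
Let $H\subseteq\{\pm1\}^n$ and $1\le d\le n$. Let $\psi:S^q\to\R^n$ be an odd continuous map such that each $y$ in its image satisfies $\|y\|_1=1$, $\|y\|_\infty\le2/d$, and $h\cdot y=1$ for some $h\in H$. Then $q\le C\log(2|H|)\log(2n/d)$.
\end{lemma}

\begin{proof}
Put $\tau=4\log(2|H|)$, $a=\log(1+2n/d)>1$ and $p=1+1/a$. For $y\in\R^n$ write $z=ny$ and define
\[
A(y)=\frac1\tau\log\Big(\frac1{|H|}\sum_{h\in H}\cosh(\tau\,h\cdot y)\Big),\qquad
B(y)=\frac1n\sum_{j=1}^n\big(1+(z^j)^2\big)^{p/2},\qquad \Phi=A-\frac{B^2}{60}.
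\]
The function $\Phi$ is smooth and even, and $\Phi(0)<0$. We have $A\le\|y\|_1\le B$ and $B\ge1$. Hence $\{\Phi\ge0\}$ is compact and $B\le60$ on it. On the image of $\psi$ we have $A\ge3/4$ and $(1+(z^j)^2)^{p/2}\le(1+|z^j|)^p\le\ee(1+|z^j|)$. So there $B\le2\ee$ and $\Phi>1/4$.

The Hessian of $A$ is $\tau$ times the covariance matrix of a random vector with values in $H\cup-H$. Thus $\nabla^2A\preceq\tau\Sigma$, where $\Sigma=\Sigma(y)$ is positive semidefinite with unit diagonal. Also $\nabla^2(B^2)\succeq2\nabla^2B\succeq2\Lambda$, where $\Lambda$ is diagonal with entries $\frac na(1+(z^j)^2)^{p/2-1}$. Therefore $\nabla^2\Phi\preceq\tau\Sigma-\Lambda/30$. On $\{\Phi\ge0\}$,
\[
\tr(\Lambda^{-1/2}\Sigma\Lambda^{-1/2})=\frac an\sum_j\big(1+(z^j)^2\big)^{1-p/2}\le aB\le60a.
\]
So at each point of this set, $\nabla^2\Phi$ is negative definite on a subspace of codimension at most $1800\tau a$.

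Now regard $\Phi$ as a function on the manifold $\{\Phi>0\}/\pm1$. By \cite[Corollary 6.8]{Milnor} there is a Morse function $\tilde\Phi$ on it with $|\tilde\Phi-\Phi|<1/20$ which has the same Hessian property on the compact set $\{\Phi\ge1/20\}$. Take a regular value $t\in(1/10,1/5)$. The set $Y=\{\tilde\Phi\ge t\}$ is compact. By \cite[Theorem 3.5]{Milnor} it is homotopy equivalent to a CW complex of dimension at most $1800\tau a$.

The odd map $\psi$ induces maps $\R P^q\to Y\to(\R^n\setminus\{0\})/\pm1$. Their composition pulls the class in $H^1(\,\cdot\,;\mathbb Z/2)$ of the double cover back to the corresponding class of $\R P^q$, whose $q$-th power is non-zero. Hence $H^q(Y;\mathbb Z/2)\ne0$ and $q\le1800\tau a$.
\end{proof}

\begin{proof}[Proof of \eqref{second}]
We may assume $d\ge2$. Let $K=X\cap[-1,1]^n$ and $L=\lfloor\log_2e(X)\rfloor$, so that $1\le L\le d$. Apply Lemma~\ref{halving} to the vertices of $K$ to obtain $H$.

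Let $q=\lfloor d/2\rfloor$. For a face $F$ of $K$ of dimension at most $q$, put $\sigma(F)^j=\pm1$ if the $j$-th coordinate is identically $\pm1$ on $F$, and $\sigma(F)^j=0$ otherwise. These equations cut out the affine hull of $F$ in $X$, so $\sigma(F)$ has at least $d/2$ non-zero entries. Send the barycentre of $F$ to $\sigma(F)/\|\sigma(F)\|_1$, and extend affinely over the barycentric subdivision of the $q$-skeleton of $K$. This map is odd.

For a chain of faces $F_0\subset F_1\subset\cdots$, the vector $h\in H$ belonging to a vertex of $F_0$ agrees with every $\sigma(F_i)$ on its support. So every $y$ in the image satisfies $h\cdot y=\|y\|_1=1$ for some $h\in H$, and $\|y\|_\infty\le2/d$. The $q$-skeleton is $(q-1)$-connected, so there is an odd map from $S^q$ into it \cite[Proposition 5.3.2]{Matousek}.

Write $\ell=\log(2n/d)\ge\log2$. Lemma~\ref{morse} now gives $d\le C\ell L\log(2\ee n/L)$, that is, $d/L\le C\ell(\ell+\log(d/L))$. Since $\log t\le\sqrt t$, this implies $d/L\le C\ell^2$, which is \eqref{second}.
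\end{proof}

\section{Equilateral sets in arbitrary normed spaces}

\subsection*{Notation}

Let $X=(\R^d,\|\cdot\|)$ have unit ball $K$. We write $\gamma$ and $\varphi$ for the standard Gaussian measure and density, in any dimension. Fix $m\ge3$, let $E$ be the set of pairs in $[m]$, and put $N=\binom m2$. For a configuration $x=(x_1,\dots,x_m)\in\R^{dm}$ and $\alpha=\{i,j\}\in E$, write $\|x\|_\alpha=\|x_i-x_j\|$. Coordinates of vectors in $\R^E$ are written as subscripts. For $r\in(0,\infty)^E$ define
\[
\Omega(r)=\{x:\|x\|_\alpha\le r_\alpha\text{ for all }\alpha\in E\},\qquad G(r)=\gamma(\Omega(r)),
\]
and let $\mu_r$ be $\gamma$ conditioned on $\Omega(r)$. Let $\one\in\R^E$ be the all-ones vector, let $u_\alpha$ be the standard basis vectors, and put $\mu=\mu_{\one}$. The key quantity is
\[
R=\log\frac{G(\one+u_\alpha)}{G(\one)},
\]
which does not depend on $\alpha$. By the triangle inequality, $\Omega(\one+u_\alpha)$ is obtained from $\Omega(\one)$ by deleting the constraint on the pair $\alpha$.

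\subsection*{Idea of the construction}

If $R$ is large, then in a random configuration from $\mu_r$ all constraints are almost tight, and this holds for every $r$ near $\one$. We couple these configurations so that they depend continuously on $r$. A fixed point then has all distances exactly $1$.

To see that $R$ is large, we resample the points one after another. If $R$ were small, the region available to one point would hardly depend on any single other point, so its centre would hardly move. But the constraints are translation invariant, and this forces the centre to move.

\begin{proposition}\label{exact}
If $3\le m\le d$ and $R^2\ge200\,dm\log d$, then $e(X)\ge m$.
\end{proposition}

\begin{proposition}\label{gain}
For $m\ge C$, the linear coordinates on $X$ can be chosen so that $R\ge cd/(m^3\log m)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{general}]
Since $e(X)\ge2$, we may assume that $d$ is large. Take $m=\lfloor c'(d/\log^3d)^{1/7}\rfloor$. If $c'$ is small enough, Proposition~\ref{gain} gives $R^2\ge c^2d^2/(m^6\log^2d)\ge200\,dm\log d$, and Proposition~\ref{exact} applies.
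\end{proof}

Both propositions use the following lemma.

\begin{lemma}\label{concave}
The function $\log G$ is concave, $G(tr)\le t^{dm}G(r)$ for $t\ge1$, and
\begin{equation}\label{growth}
G(\one+\rho)\le G(\one)\exp\Big(\frac{2d}{m-1}\|\rho\|_1\Big)\qquad\text{for all }\rho\in[0,\infty)^E.
\end{equation}
\end{lemma}

\begin{proof}
We have $\Omega((1-t)r+tr')\supseteq(1-t)\Omega(r)+t\Omega(r')$ for $0\le t\le1$, so concavity follows from the Pr\'ekopa--Leindler inequality. The second claim holds because $\Omega(tr)=t\Omega(r)$ and $\varphi$ decreases along rays. Finally, $G$ is invariant under permutations of $[m]$, and the average of $\rho$ over these is $(\|\rho\|_1/N)\one$. So the first two claims give $G(\one+\rho)\le(1+\|\rho\|_1/N)^{dm}G(\one)$, which implies \eqref{growth}.
\end{proof}

\subsection*{Proof of Proposition~\ref{exact}}

Put $S=(m-1)R/(4d)$ and $\Delta=\{\rho\in[0,\infty)^E:\|\rho\|_1\le S\}$. By \eqref{growth}, $S\le1/2$.

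\medskip\noindent\emph{Step 1: all constraints are almost tight.} Let $\rho\in\Delta$ and $r=\one+\rho$, and let $\lambda$ be a supergradient of $\log G$ at $r$. We have $G(r+u_\alpha)\ge G(\one+u_\alpha)=\ee^RG(\one)$, while $G(r)\le\ee^{R/2}G(\one)$ by \eqref{growth}. Hence $\lambda_\alpha\ge R/2$ for every $\alpha$. It follows that $G(r-s)\le\ee^{-R\|s\|_1/2}G(r)$ for all $s\in[0,1)^E$.

Suppose that $x\in\Omega(r)$ and $\sum_\alpha(r_\alpha-\|x\|_\alpha)\ge S/2$. Round each term down to a multiple of $S/(4N)$. This shows that $x\in\Omega(r-\frac S{4N}a)$ for some vector $a$ of non-negative integers with sum $N$. There are at most $4^N$ such vectors, so
\begin{equation}\label{tight}
\mu_r\Big\{x:\sum_\alpha(r_\alpha-\|x\|_\alpha)\ge S/2\Big\}\le4^N\ee^{-RS/8}.
\end{equation}

\noindent\emph{Step 2: coupling.} Let $\xi$ be uniform in $(0,1)^{dm}$. Let $T_r:(0,1)^{dm}\to\Omega(r)$ be the Knothe map \cite{Knothe} for which $T_r(\xi)$ has law $\mu_r$. Its $i$-th coordinate depends only on $\xi^1,\dots,\xi^i$, and is an increasing $C^1$ function of $\xi^i$. The product $J_r$ of these $dm$ diagonal derivatives satisfies $\varphi(T_r)J_r=G(r)$.

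Let $T=\sum_vw_vT_{r(v)}$ be a finite convex combination of such maps. It is again triangular and increasing; let $J$ be the product of its diagonal derivatives. As in the transport proof of the Pr\'ekopa--Leindler inequality, the AM--GM inequality and the log-concavity of $\varphi$ give $\varphi(T)J\ge\prod_vG(r(v))^{w_v}$. Changing variables one coordinate at a time, we obtain
\begin{equation}\label{knothe}
\Pr(T(\xi)\in A)\le\gamma(A)\prod_vG(r(v))^{-w_v}\qquad\text{for every Borel set }A.
\end{equation}

Put $h=1/(dm)$. For $\rho\in\Delta$ and $v\in(h\mathbb Z_{\ge0})^E$ let $w_v(\rho)=\prod_\alpha\max\{0,1-|\rho_\alpha-v_\alpha|/h\}$. These weights satisfy
\[
\sum_vw_v(\rho)=1,\qquad\sum_vw_v(\rho)v=\rho,\qquad\sum_v|w_v(\rho)-w_v(\rho')|\le\frac2h\|\rho-\rho'\|_1.
\]
Define
\[
y(\rho)=\sum_vw_v(\rho)T_{\one+v}(\xi),\qquad s(\rho)=\big(1+\rho_\alpha-\|y(\rho)\|_\alpha\big)_{\alpha\in E}.
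\]
By convexity $y(\rho)\in\Omega(\one+\rho)$, so $s(\rho)$ has non-negative coordinates. If $w_v(\rho)>0$, then $\one+\rho\le(1+h)(\one+v)$ coordinatewise, and Lemma~\ref{concave} gives $G(\one+\rho)\le\ee\,G(\one+v)$. So \eqref{tight} and \eqref{knothe} yield, for each $\rho\in\Delta$,
\begin{equation}\label{onepoint}
\Pr\big(\|s(\rho)\|_1\ge S/2\big)\le\ee\,4^N\ee^{-RS/8}.
\end{equation}

\noindent\emph{Step 3: a fixed point.} Every configuration $T_{\one+v}(\xi)$ that occurs with positive weight has diameter at most $2$. So for every $\xi$, the map $s$ is Lipschitz in the $\ell_1$ norm with constant $1+4N/h\le5N/h$.

Let $\Delta'$ be the set of points of $\Delta$ whose coordinates are multiples of $hS/(10N^2)$. Rounding $\rho\in\Delta$ down to $\Delta'$ changes $\|s(\rho)\|_1$ by at most $S/2$. We have $|\Delta'|\le(1+10N^2dm)^N$, so $\ee\,4^N|\Delta'|\le d^{10N}$. On the other hand,
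\[
\frac{RS}8=\frac{(m-1)R^2}{32d}\ge12N\log d.
\]
By \eqref{onepoint} and the union bound, there is a $\xi$ such that $\|s(\rho)\|_1<S/2$ on all of $\Delta'$. For this $\xi$, the continuous map $s$ sends $\Delta$ into itself. By Brouwer's theorem $s(\rho)=\rho$ for some $\rho$. This says that $\|y(\rho)\|_\alpha=1$ for all $\alpha\in E$. \qed

\subsection*{Proof of Proposition~\ref{gain}}

We use the solution of the slicing problem by Klartag and Lehec \cite{KL} in the following form (see \cite{Ball} for the passage from convex bodies to densities): \emph{an even log-concave probability density on $\R^d$ with covariance matrix $\beta I$ is everywhere at most $(C/\sqrt\beta)^d$.}

For a convex body $Z\subset\R^d$, let $b(Z)$ and $\Cov(Z)$ be the mean and the covariance matrix of $\gamma$ conditioned on $Z$. By the Brascamp--Lieb inequality \cite{BL}, $\Cov(Z)\preceq I$. We also need the standard consequence
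\begin{equation}\label{shift}
|b(Z')-b(Z)|^2\le2\log\frac{\gamma(Z)}{\gamma(Z')}\qquad\text{for convex bodies }Z'\subseteq Z.
\end{equation}
Indeed, the logarithmic Laplace transform of $\gamma$ conditioned on $Z$ has Hessian $\Cov(Z-v)\preceq I$ at $v$. So the mean of $\ee^{v\cdot(z-b(Z))}$ over $Z$ is at most $\ee^{|v|^2/2}$. For $v=b(Z')-b(Z)$, its mean over $Z'$ is at least $\ee^{|v|^2}$ by Jensen's inequality, and \eqref{shift} follows.

Let $Z_i(x)=\bigcap_{l\ne i}(x_l+K)$. Under $\mu$, the law of $x_i$ given the other points is $\gamma$ conditioned on $Z_i(x)$. If $\rho\ge0$ is supported on the pairs containing $i$, put $Z_i^\rho(x)=\bigcap_{l\ne i}(x_l+(1+\rho_{\{i,l\}})K)$. Integrating over $x_i$ first shows that $\E_\mu[\gamma(Z_i^\rho)/\gamma(Z_i)]\le G(\one+\rho)/G(\one)$. So by Jensen's inequality
\begin{equation}\label{enlarge}
\E_\mu\log\frac{\gamma(Z_i^\rho)}{\gamma(Z_i)}\le\log\frac{G(\one+\rho)}{G(\one)}\le\frac{2d}{m-1}\|\rho\|_1.
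\end{equation}

\noindent\emph{Step 1: the coordinates.} Put $\beta=1/\log m$ and $\bar x=\frac1m\sum_ix_i$. Let $\Omega_0=\{x\in\Omega(\one):\bar x=0\}$. For $x$ uniform in $\Omega_0$, the vector $x_1-x_2$ has an even log-concave density supported in $K$. Choose coordinates in which its covariance matrix is $\beta I$. With probability at least $1/2$ this vector has Euclidean norm at most $\sqrt{2d}$. So the bound on its density gives
\begin{equation}\label{bigK}
\gamma(K)\ge(c\sqrt\beta)^d.
\end{equation}

Under $\mu$, the mean $\bar x$ is Gaussian with covariance $I/m$. It is independent of $x^\circ=(x_i-\bar x)_i$, whose density on $\Omega_0$ is proportional to $\ee^{-|x^\circ|^2/2}$. This weight is decreasing in $|x^\circ|^2=\frac1m\sum_{i<j}|x_i-x_j|^2$. Hence the expectation of $|x^\circ|^2$ is at most its value for the uniform measure. By symmetry,
\begin{equation}\label{moments}
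\E_\mu|x_i-x_j|^2\le\beta d\qquad\text{and}\qquad\E_\mu|x_i|^2\le d.
\end{equation}

\noindent\emph{Step 2: the centre moves little if $R$ is small.} Define
\[
f(x)=b(Z_m(x))+\bar x/m.
\]
Let $P_i$ be the conditional expectation under $\mu$ given all points except $x_i$. It is an orthogonal projection of $L^2(\mu;\R^d)$, whose norm we denote by $\|\cdot\|_\mu$.

For $i<m$ and $\rho=u_{\{i,m\}}$, the body $Z_m^\rho(x)=\bigcap_{l\ne i,m}(x_l+K)$ does not depend on $x_i$. So \eqref{shift} and \eqref{enlarge} give $\|b(Z_m)-P_ib(Z_m)\|_\mu^2\le2R$, and for $i=m$ the left side is zero. Also $\|\bar x-P_i\bar x\|_\mu^2\le d/m^2$, since $\Cov(Z_i)\preceq I$. Thus
\[
D:=\sum_i\|f-P_if\|_\mu^2\le4mR+2d/m^3.
\]

Draw $x$ from $\mu$. For $i=1,\dots,m$ in turn, replace $x_i$ by a fresh sample $x_i'$ from its conditional law given the current positions of the other points. Every intermediate configuration has law $\mu$, and so does the final one, $x'$. We claim that
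\begin{equation}\label{motion}
\E|f(x')-f(x)|^2\le4D\le\delta^2d,\qquad\text{where }\delta^2=\frac{16mR}d+\frac8{m^3}.
\end{equation}
This is a form of Gao's union bound for projections, and we follow the short argument of \cite{OV}. Put $f_{m+1}=f$ and $f_i=P_if_{i+1}$. The left side of \eqref{motion} equals $2Q$, where $Q=\langle f,f-f_1\rangle$. By the Cauchy--Schwarz inequality and Pythagoras' theorem,
\[
Q=\sum_i\langle f-P_if,\,f_{i+1}-f_i\rangle\le\sqrt D\,\big(\|f\|_\mu^2-\|f_1\|_\mu^2\big)^{1/2}\le\sqrt{2DQ}.
\]
Hence $Q\le2D$, which proves the claim. It remains to bound $\delta$ from below.

\medskip\noindent\emph{Step 3: good outcomes.} Given $x$, and for $y\in\R^{dm}$, let
\[
W_i(y)=\bigcap_{l<i}(y_l+K)\cap\bigcap_{l>i}(x_l+K).
\]
Define $W_i^+(y)$ in the same way with $(1+2/m)K$ in place of $K$. The conditional density of $x'$ given $x$ is
\[
p(y)=\prod_{i=1}^m\frac{\varphi(y_i)}{\gamma(W_i(y))}
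\]
if $y_i\in W_i(y)$ and $\gamma(W_i(y))>0$ for all $i$, and is zero otherwise. By Markov's inequality, each of the following fails with probability at most $1/10$.
\begin{enumerate}
\item[(a)] $\gamma(Z_1(x))\ge\ee^{-25d}\gamma(K)$.
\item[(b)] $\prod_i\gamma(W_i^+(x'))\le\ee^{40d}\prod_i\gamma(W_i(x'))$.
\item[(c)] $\tr\Cov(Z_m(x'))\le10\beta d$.
\item[(d)] $|f(x')-f(x)|^2\le10\delta^2d$.
\end{enumerate}
For (a), the symmetry of $K$ gives $\gamma(x_2+K)\ge\ee^{-|x_2|^2/2}\gamma(K)$. Therefore
\[
\log\frac{\gamma(K)}{\gamma(Z_1)}\le\log\frac{\gamma(x_2+K)}{\gamma(Z_1)}+\frac{|x_2|^2}2.
\]
Since $Z_1\subseteq x_2+K\subseteq\bigcap_{l\ne1}(x_l+2K)$, the right side is non-negative, and its mean is at most $2d+d/2$ by \eqref{enlarge} and \eqref{moments}.

For (b), note that $W_i(x')$ is the body $Z_i$ of the $i$-th intermediate configuration. So by \eqref{enlarge} each $\log(\gamma(W_i^+)/\gamma(W_i))$, which is non-negative, has mean at most $4d/m$. For (c), use $\E\tr\Cov(Z_m)\le\E|x_m-x_1|^2\le\beta d$. Finally, (d) follows from \eqref{motion}.

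We can therefore fix an $x$ satisfying (a) such that $\int_{\mathcal G}p\ge1/2$, where $\mathcal G$ is the set of those $y$ with $p(y)>0$ for which (b), (c) and (d) hold with $x'=y$.

\medskip\noindent\emph{Step 4: the translation part of $x'$ is spread out.} For $y\in\mathcal G$ and $t\in Z_1(x)$, define $\tilde y$ by $\tilde y_i=(1-\frac1m)y_i+\frac1mt$. By convexity,
\[
W_i(\tilde y)\supseteq(1-\tfrac1m)W_i(y)+\tfrac1mt\ni\tilde y_i,
\]
so $p(\tilde y)>0$. For $l<m$, both $y_l$ and $t$ lie in $x_m+K$. So $\|\tilde y_l-y_l\|\le2/m$, and hence $W_i(\tilde y)\subseteq W_i^+(y)$. Also $|\tilde y|^2\le|y|^2+|t|^2$. By (b) we get
\begin{equation}\label{contract}
p(\tilde y)\ge\ee^{-40d}\ee^{-|t|^2/2}p(y).
\end{equation}

Describe $y$ by its shape $z=(y_i-y_m)_{i<m}$ and its position $s=y_m$. This change of variables has Jacobian $1$. Let $q(z)=\int p(z,s)\,ds$. The configuration $\tilde y$ has shape $(1-\frac1m)z$ and position $(1-\frac1m)s+\frac1mt$. Integrating \eqref{contract} over $t\in Z_1(x)$ gives
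\[
q\big((1-\tfrac1m)z\big)\ge m^{-d}\ee^{-40d}(2\pi)^{d/2}\gamma(Z_1(x))\,p(z,s).
\]
By (a) and \eqref{bigK}, it follows that
\begin{equation}\label{spread}
p(z,s)\le(Cm/\sqrt\beta)^d\,q\big((1-\tfrac1m)z\big)\qquad\text{for all }(z,s)\in\mathcal G.
\end{equation}

\noindent\emph{Step 5: the centre follows translations.} Fix a shape $z$ that occurs in $\mathcal G$, and put $Z=Z_m(z,0)$. Up to an additive constant, $f(z,s)=b(Z+s)+s/m$. Differentiating under the integral sign, we find that the derivative of this map in $s$ is
\[
(1+\tfrac1m)I-\Cov(Z+s)\succeq\tfrac1mI.
\]
In particular the map is injective. For $0\le\lambda\le1$ we have $1+\frac1m-\lambda\ge m^{-\lambda}$, by convexity of the right side. So if $(z,s)\in\mathcal G$, then by (c) the Jacobian determinant is at least $m^{-10\beta d}=\ee^{-10d}$.

By (d), the set $\{s:(z,s)\in\mathcal G\}$ is mapped into a Euclidean ball of radius $\delta\sqrt{10d}$. Hence this set has volume at most $(C\delta)^d$. Combining this with \eqref{spread} and with
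\[
\int q\big((1-\tfrac1m)z\big)\,dz=(1-\tfrac1m)^{-d(m-1)}\le\ee^d,
\]
we obtain
\[
\frac12\le\int_{\mathcal G}p\le\Big(\frac{Cm\delta}{\sqrt\beta}\Big)^d.
\]
Thus $16mR/d+8/m^3=\delta^2\ge c/(m^2\log m)$. For $m\ge C$ the term $8/m^3$ is less than half of the right side, and so $R\ge cd/(m^3\log m)$. \qed

\end{document}
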